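\documentclass[11pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\B}{\mathfrak B}
\newcommand{\ep}{\varepsilon}
\newcommand{\dimh}{\dim_{\rm H}}
\newcommand{\dimp}{\dim_{\rm P}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Uniform dimension results for stationary increments]
{Uniform dimension results for processes with stationary increments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Kaufman's uniform Hausdorff and packing dimension theorem for every
Gaussian process in $\R^d$ with stationary increments of size $|h|^{H+o(1)}$,
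where $0<H<1$ and $Hd\ge1$. Neither the Markov property nor local nondeterminism
is assumed, and for i.i.d.\ coordinates the conditions are also necessary.
The same hypothesis on the increments gives jointly continuous local times
when $Hd<1$, and implies that images of compact sets are Salem sets, with interior
points above the critical dimension. The proofs rest on two covering principles
for curves in a Banach space. We apply the results to random Weierstrass functions,
Gaussian Fourier series, self-similar stable processes and random fields.
\end{abstract}

\maketitle

\section{Preliminaries}

Kaufman \cite{K69} discovered that, outside a single null event, planar Brownian
motion doubles the Hausdorff dimension of every set of times. A process $X$ in
$\R^d$ is said to satisfy a uniform dimension result with index $H$ if, almost surely,
\begin{equation}\label{UD}
\dimh X(E)=\frac1H\dimh E\quad\text{and}\quad \dimp X(E)=\frac1H\dimp E
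\quad\text{for all Borel sets }E.
\end{equation}
Here $\dimh$ and $\dimp$ are Hausdorff and packing dimension; see \cite{Fal}.
The Hausdorff dimension of $X(E)$ for one fixed $E$ can usually be found from the
laws of single increments. In \eqref{UD} the set may depend on the path, and one
has to control the process at arbitrarily many times at once. There are two
classical ways to do so.

The first is the Markov property. Hawkes and Pruitt \cite{HP} and Perkins and Taylor
\cite{PT} used it for stable L\'evy processes. Sun, Xiao, Xu and Zhai \cite{SXXZ}
developed their arguments into two general covering principles and proved \eqref{UD}
for Markov processes with an approximate scaling property. Inverse images are
treated in a similar way in \cite{SXY,PXY}.

The second is local nondeterminism, introduced by Berman \cite{B73} and extended by
Pitt \cite{Pitt} and Nolan \cite{Nolan}. Roughly, it requires that the error in
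predicting $X(t)$ from $X(t_1),\dots,X(t_n)$ be comparable to the error in predicting
it from the nearest observation. Monrad and Pitt \cite{MP} derived uniform dimension
results for Gaussian fields from a strong form of this property. Its variants also
underlie the theorems on jointly continuous local times \cite{B73,Pitt,GH,Nolan,KS}
and those on Salem sets and interior points of Gaussian images \cite{Kah,SX}.
See \cite{KWX} for the Brownian sheet, and \cite{KLPX,Zhan} for recent uniform
dimension theorems for SPDEs and for SLE.

Local nondeterminism is a real restriction, even for Gaussian processes with
stationary increments; see Cuzick \cite{Cuz}. The known spectral conditions for it
require the spectral measure to be well spread out \cite{SX,LX}, and it fails for
the Gaussian Weierstrass function (Section \ref{sec:gauss}). Without it, the
second moment method of \cite{B69} yields a continuous occupation density only when
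$Hd<1/2$, half of the expected range, and does not yield \eqref{UD}.

The purpose of this paper is to show that, for Gaussian processes with stationary
increments, neither tool is needed. If the increments have size $|h|^{H+o(1)}$ with
$0<H<1$, then the following hold, just as for fractional Brownian motion.
\begin{itemize}
\item If $Hd\ge1$, then \eqref{UD} holds.
\item If $Hd<1$, there is a jointly continuous local time, and a uniform dimension
formula holds for inverse images.
\item The image of a compact set $E$ is a Salem set, and it has interior points when
$\dimh E>Hd$.
\end{itemize}
This is Theorem \ref{main}. Its assertions on local times and Fourier decay also cover
symmetric $\alpha$-stable processes with $\alpha\ge1$. Theorem \ref{converse} is a
converse: it completes the characterization of \eqref{UD}, for $0<H<1$, among Gaussian
processes with stationary increments and i.i.d.\ coordinates.

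The two covering principles of Section 2 take the place of those in \cite{SXXZ}.
The first says that, although finitely many observations may predict $X$ very well
at other times, they can do so at only a few times. The second says that an approximate
linear relation among $n$ values of $X$ determines half of the $n$ times. Its proof
borrows the pattern of the broad--narrow dichotomy of Bourgain and Guth \cite{BG}.
In Section 3 we combine these principles with the moment method of Berman, Pitt and
Kahane, and with a decomposition into uniformly branching pieces that is standard in
fractal geometry (cf.\ \cite{Bou}). Section 4 contains examples and the extension to
random fields.

Throughout, $X=\{X(t),t\in\R\}$ is a measurable symmetric $\alpha$-stable process in
$\R^d$ with stationary increments, where $1\le\alpha\le2$. For $\alpha=2$ this means
a centered Gaussian process. The coordinates may be dependent. Subtracting $X(0)$
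affects none of our conclusions, so we take $X(0)=0$. Put
$x_\theta(t)=\langle\theta,X(t)\rangle$ for $\theta\in\R^d$. The formula
$$\E e^{iY}=\exp(-\|Y\|^\alpha)$$
defines a norm on the linear span of these variables (see \cite{ST}), and we write
$\B$ for the completion. Our basic assumption is the following.

\medskip
(A1)\ There is $H\in(0,1)$ such that $\log\|x_\theta(h)\|/\log|h|\to H$ as $h\to0$,
uniformly over unit vectors $\theta$.
\medskip

The letter $C$ stands for a finite positive constant whose value can change from line
to line. In almost sure statements it may be random.

\section{The covering principles}

In this section we assume (A1). After a linear change of time we have, for every $\ep>0$,
\begin{equation}\label{incr}
C_\ep^{-1}h^{H+\ep}|\theta|\le\|x_\theta(t+h)-x_\theta(t)\|\le C_\ep h^{H-\ep}|\theta|,
\qquad 0<h\le1 .
\end{equation}
Since the increments are stationary, $U_ux_\theta(t)=x_\theta(t+u)-x_\theta(u)$
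defines a strongly continuous group of linear isometries of $\B$. Fix an even smooth
probability density $\varphi$ supported in $[-1,1]$. For $0<g\le1$ let
$$x^g_\theta(t)=\int\varphi(u)x_\theta(t+gu)\,du,\qquad A_g=\int\varphi(u)U_{gu}\,du .$$
The contraction $A_g$ maps each increment of $x_\theta$ to the corresponding increment
of $x^g_\theta$. For $k\ge1$,
$$\partial^kx^g_\theta(t)=(-g)^{-k}\int\varphi^{(k)}(u)\big(x_\theta(t+gu)-x_\theta(t)\big)\,du .$$
Hence $U_u\partial^kx_\theta^g(t)=\partial^kx_\theta^g(t+u)$, and \eqref{incr} gives
\begin{equation}\label{smooth}
\|x_\theta(t)-x^g_\theta(t)\|+\sum_{k=1}^3g^k\|\partial^kx^g_\theta(t)\|
\le C_\ep g^{H-\ep}|\theta| .
\end{equation}

Both principles come from one observation: increments of very different lengths can be
told apart by the operators $A_g$, so they cannot all be close to a subspace of small
dimension.

\begin{lem}\label{sep}
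Let $k\ge0$ be an integer and $\eta\in(0,1)$. The following holds for all sufficiently
small $\rho>0$. Let $Z\subseteq[0,1]$ be $\rho$-separated. Suppose that for each $t\in Z$
there is a subspace $V_t\subseteq\B$ of dimension at most $k$ such that
$$\min_{|\theta|=1}\dist\big(x_\theta(t')-x_\theta(t),V_t\big)\le\rho^\eta|t'-t|^H
\quad\text{for all }t'\in Z .$$
Then $\#Z\le\rho^{-\eta}$.
\end{lem}

\begin{proof}
Suppose $\#Z>\rho^{-\eta}$, and let $G=\lfloor\rho^{-\eta/(4k+4)}\rfloor$. Put $Z_0=Z$.
Given $Z_i$, cut its convex hull into $2G^2$ equal intervals, and let $Z_{i+1}$ be the part
of $Z_i$ in an interval containing the most points. For small $\rho$ we have
$(2G^2)^k\le\rho^{-\eta}$, so $Z_k$ has at least two points. Fix $t\in Z_k$. For
$0\le i\le k$ choose $t_i\in Z_i$ with $h_i:=|t_i-t|\ge\frac12\diam Z_i$. Then
$h_i\ge\rho$ and $h_{i+1}\le h_i/G^2$.

By assumption there are unit vectors $\theta_i$ such that each of the $k+1$ vectors
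$$e_i=h_i^{-H}\big(x_{\theta_i}(t_i)-x_{\theta_i}(t)\big)$$
is within $\rho^\eta$ of $V_t$. So there are real numbers $a_j$ with $\max_j|a_j|=1$ and
\begin{equation}\label{dep}
\Big\|\sum_{j=0}^ka_je_j\Big\|\le(k+1)\rho^\eta .
\end{equation}
For $\rho^2\le g\le1$, \eqref{smooth} gives
$$\|e_j-A_ge_j\|\le C_\ep\rho^{-2\ep}(g/h_j)^H,\qquad
\|A_ge_j\|\le C_\ep\rho^{-2\ep}(h_j/g)^{1-H}.$$
Pick $i$ with $|a_i|=1$ and let $\Pi=A_{h_i/G}-A_{Gh_i}$, omitting the second term if $i=0$.
Then $\|\Pi\|\le2$. By the last display, $\|\Pi e_i-e_i\|$ and all $\|\Pi e_j\|$ with $j\ne i$
are at most $C_\ep\rho^{-2\ep}G^{-\min\{H,1-H\}}$. Applying $\Pi$ in \eqref{dep} and using
\eqref{incr}, we get
$$C_\ep^{-1}\rho^\ep\le\|e_i\|\le C\rho^\eta+C_\ep\rho^{-2\ep}G^{-\min\{H,1-H\}}.$$
If $\ep$ is small in terms of $\eta,k,H$, this is false for small $\rho$.
\end{proof}

For a subspace $V\subseteq\B$ let
$$D_V(t)=\min_{|\theta|=1}\dist(x_\theta(t),V).$$
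In the Gaussian case this is, up to a constant factor, the smallest conditional standard
deviation of $X(t)$ given $V$. The first covering principle will give the uniform lower
bounds in \eqref{UD}.

\begin{lem}\label{cov1}
For all $k\ge0$ and $\ep\in(0,1)$ there is a constant $C$ such that, whenever $\dim V\le k$
and $0<\rho\le1$, the set $\{t\in[0,1]:D_V(t)\le\rho^H\}$ can be covered by $C\rho^{-\ep}$
intervals of length $\rho$.
\end{lem}

\begin{proof}
We may assume that $\rho$ is small. Let $Z$ be a maximal $\rho^{1-\ep/2}$-separated subset
of this set, and let $V_t=V+\{x_\theta(t):\theta\in\R^d\}$. Distinct $t,t'\in Z$ satisfy
$\rho^H\le\rho^{\ep H/2}|t'-t|^H$. Lemma \ref{sep}, with $k+d$ and $\eta=\ep H/2$, gives
$\#Z\le\rho^{-\ep/2}$. The $\rho^{1-\ep/2}$-neighbourhood of a point is covered by
$3\rho^{-\ep/2}$ intervals of length $\rho$, and the lemma follows.
\end{proof}

For local times and Fourier decay we must count linear relations in which each of
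$n$ values takes part. Let
$$S_\rho=\Big\{t\in[0,1)^n:\ \Big\|\sum_{j=1}^nx_{\theta_j}(t_j)\Big\|\le\rho^H
\text{ for some }\theta_1,\dots,\theta_n\text{ with }\tfrac14\le|\theta_j|\le1\Big\}.$$
This set contains all $t$ whose coordinates coincide in pairs. The second covering principle
says that it is essentially no larger. Given an integer $M\ge2$, an \emph{interval of level} $i$
is an interval $[lM^{-i},(l+1)M^{-i})\subseteq[0,1)$ with $l$ an integer. A \emph{cube of level}
$i$ is a product of $n$ such intervals.

\begin{lem}\label{cov2}
For all $n\ge2$ and $\ep>0$ there are integers $m$ and $M_0$ with the following property.
Let $M\ge M_0$, $\rho=M^{-m}$ and $b_0,\dots,b_{m-1}\ge1$. Let $E\subseteq[0,1)$, and suppose
that each interval of level $i<m$ contains at most $b_i$ intervals of level $i+1$ that meet $E$.
Then $S_\rho\cap E^n$ meets at most $\rho^{-\ep}(b_0\cdots b_{m-1})^{n/2}$ cubes of level $m$.
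\end{lem}

\begin{proof}
Choose an integer $q\ge5$, and then $m$, so that
\begin{equation}\label{param}
\frac{8n}{q+1}\le\frac\ep3,\qquad n\Big(\frac qH+1\Big)+qnd\le\frac{\ep m}3 .
\end{equation}
Below, $M$ is large, and constants may depend on $n,q,m$ but not on $M$ or $E$.
We write $M^{o(1)}$ for a bound that is $O(M^\eta)$ for every $\eta>0$, uniformly in all
other variables.

\smallskip
\emph{Step 1 (Fixing the coefficients).}
Take an $M^{-q}$-net of $\{\frac14\le|\theta|\le1\}^n$ with at most $CM^{qnd}$ points.
Fix a point $(\theta_1,\dots,\theta_n)$ of the net and write $x_j=x_{\theta_j}$. Let $S$ be
the set of $t\in S_\rho\cap E^n$ for which the vectors in the definition of $S_\rho$ can be
chosen within $M^{-q}$ of the $\theta_j$. We use the same net point at all levels.

Fix $i\ge0$ with $i+1\le m-q/H$; then also $i+q+1\le m$. Put
$$\delta=M^{-i-1},\qquad w_j=\delta^{1-H}\partial x_j^\delta,\qquad z_j=\delta\,\partial w_j .$$
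By \eqref{smooth}, the norms of $w_j$, $z_j$ and $\delta\,\partial z_j$ are at most $M$.
The operator $-\delta^{-H}\int\varphi'(u)U_{\delta u}\,du$ has norm at most $C\delta^{-H}$ and
maps $x_\theta(t)$ to $\delta^{1-H}(\partial x^\delta_\theta(t)-\partial x^\delta_\theta(0))$.
Apply it to the relation defining $S_\rho$, and afterwards replace the coefficients by the
$\theta_j$, using \eqref{smooth} and linearity in $\theta$. Since $(\rho/\delta)^H\le M^{-q}$,
we obtain
\begin{equation}\label{rel}
\Big\|\sum_{j=1}^n\big(w_j(t_j')-w_j(t_j)\big)\Big\|\le CM^{1-q}\qquad\text{for all }t,t'\in S .
\end{equation}

\smallskip
\emph{Step 2 (A dichotomy).}
For each $t\in S$ there is $J\subseteq\{1,\dots,n\}$ such that
\begin{itemize}
\item[(a)] $\|\sum_{j\in J}a_jz_j(t_j)\|\ge M^{-2}\max_{j\in J}|a_j|$ for all real $a_j$;
\item[(b)] each $z_j(t_j)$ with $j\notin J$ is within $CM^{-2}$ of a linear combination of the
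$z_l(t_l)$, $l\in J$, whose coefficients are bounded by $C$.
\end{itemize}
Indeed, start with all the indices. If (a) fails, normalize the offending coefficients so that
$\max|a_j|=1$, and discard an index at which the maximum is attained. Repeat until (a) holds.
Back substitution gives (b). Let $S_J$ be the set of $t\in S$ satisfying (a) and (b), and fix a
cube $Q$ of level $i$.

\smallskip
\emph{Step 3 (The case $\#J\le n/2$).} We claim that
\begin{equation}\label{narrow}
S_J\cap Q\text{ meets at most }CM^{3n/q}\,b_i^{n/2}\text{ cubes of level }i+1 .
\end{equation}
There are at most $b_i^{n/2}$ ways to choose the intervals of level $i+1$ containing the $t_l$,
$l\in J$. Fix a choice, with left endpoints $s_l$. Put
$$g=M\delta,\qquad y_j=x_j-x_j^g,\qquad V=\operatorname{span}\{y_l(s_l):l\in J\}.$$
As $\varphi$ is even, Taylor's formula gives a bounded function $\kappa$ on $[-1,1]$ such that
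$$f(t)-\int\varphi(u)f(t+gu)\,du=g^2\int_{-1}^1\kappa(u)f''(t+gu)\,du$$
for all $C^2$ functions $f$. Take $f=x_j^\delta$, so that $f''=\delta^{H-2}z_j$. The right side is
then $Tz_j(t)$, where $T=M^2\delta^H\int_{-1}^1\kappa(u)U_{gu}\,du$ has norm at most $CM^2\delta^H$.
By \eqref{smooth}, the left side is within $M^{o(1)}\delta^H$ of $y_j(t)$. Also
$\|y_l(t_l)-y_l(s_l)\|\le M^{o(1)}\delta^H$ by \eqref{incr}. Applying $T$ in (b) therefore gives
\begin{equation}\label{old}
\dist(y_j(t_j),V)\le M^{o(1)}\delta^H,\qquad j\notin J .
\end{equation}

Fix $j\notin J$. Cut the $j$th side of $Q$ into at most $2M^{1/q}$ pieces of length at most
$M^{-1/q}g$. In one piece, let $Z$ be a maximal $M^{1/q}\delta$-separated set of values $t_j$
satisfying \eqref{old}. For distinct $u,u'\in Z$ and $h=|u'-u|$, \eqref{old} and \eqref{smooth} give
$$\dist\big(x_j(u')-x_j(u),V\big)\le M^{o(1)}\big(\delta^H+hg^{H-1}\big)
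\le M^{o(1)}M^{-\min\{H,1-H\}/q}\,h^H .$$
Since $|\theta_j|\ge\frac14$, Lemma \ref{sep} applies with $\eta=\min\{H,1-H\}/(2qm)$ and shows
that $\#Z\le M^{1/q}$. Hence $t_j$ lies in one of at most $CM^{3/q}$ intervals of level $i+1$.
This proves \eqref{narrow}.

\smallskip
\emph{Step 4 (The case $\#J>n/2$).} We claim that
\begin{equation}\label{broad}
S_J\cap Q\text{ meets at most }CM^{8n}(b_i\cdots b_{i+q})^{n/2}\text{ cubes of level }i+q+1 .
\end{equation}
Choose one of the $M^{5n}$ subcubes of $Q$ of level $i+5$. Choose also the intervals of level
$i+q+1$ containing the $t_j$, $j\notin J$, which can be done in at most
$(b_i\cdots b_{i+q})^{n/2}$ ways. Let $t,t'\in S_J$ both agree with these choices. Then
$$u:=\max_{j\in J}\frac{|t_j'-t_j|}\delta\le M^{-4},\qquad
\frac{|t_j'-t_j|}\delta\le M^{-q}\quad(j\notin J).$$
By (a), Taylor's formula and \eqref{rel},
$$M^{-2}u\le\Big\|\sum_{j\in J}\frac{t_j'-t_j}\delta\,z_j(t_j)\Big\|
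\le CM^{1-q}+CMu^2\le CM^{1-q}+CM^{-3}u .$$
Thus $u\le CM^{3-q}$. So each $t_j$ with $j\in J$ lies in one of at most $CM^3$ intervals of
level $i+q+1$, which proves \eqref{broad}.

\smallskip
\emph{Step 5 (Iteration).}
For $0\le i\le m$, take the maximum over cubes $Q$ of level $i$ of the number of cubes of level $m$
meeting $S\cap Q$, and let $F_i$ be this maximum divided by $(b_i\cdots b_{m-1})^{n/2}$.
If $i+1>m-q/H$, then trivially $F_i\le M^{n(q/H+1)}$. Otherwise \eqref{narrow} and \eqref{broad},
summed over $J$, give
$$F_i\le CM^{8n/(q+1)}F_{i+1}+CM^{8n}F_{i+q+1}.$$
By downward induction, $F_i\le(2C)^{m-i}M^{8n(m-i)/(q+1)+n(q/H+1)}$. Take $i=0$, sum over the net,
and use \eqref{param}. We find that $S_\rho\cap E^n$ meets at most
$CM^{2\ep m/3}(b_0\cdots b_{m-1})^{n/2}$ cubes of level $m$. For large $M$ this is the assertion.
\end{proof}

\section{Main result}

Statements about the sets $X(E)$ and $X^{-1}(F)$ require some regularity of the paths.
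We use the following condition.

\medskip
(A2)\ Almost surely, $X$ is locally H\"older continuous of every order less than $H$.
\medskip

In the Gaussian case (A2) is no restriction. By Kolmogorov's criterion, (A1) gives a version
satisfying it, and we always take that version.

We first turn the covering principles into moment bounds. Write $\|\cdot\|_n$ for the norm of
$L^n(\PP)$, $|\mu|$ for the total mass of a measure, and $\chi_R(y)=R^d\chi(Ry)$.

\begin{proposition}\label{mom}
Assume \eqref{incr}. Let $0<s\le1$, let $\mu$ be a measure on $[0,1)$ with $\mu(I)\le|I|^s$ for all
intervals $I$, and let $\nu$ be its image under $X$. Let $\chi$ be a real Schwartz function on $\R^d$
with $\widehat\chi$ supported in the unit ball. For every even $n$ and $\ep>0$ there is a constant $C$,
independent of $\mu$, such that for all $R\ge1$, $y\in\R^d$ and $|\xi|\ge1$,
\begin{align}
\|\nu*\chi_R(y)\|_n&\le CR^{(d-s/H)^++\ep},\label{ma}\\
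\|\widehat\nu(\xi)\|_n&\le C|\mu|^{1/2}|\xi|^{-s/(2H)+\ep}.\label{mb}
\end{align}
If $s>Hd$ and $\widehat\chi$ vanishes on $\{|\xi|<\frac14\}$, then also
\begin{equation}\label{mc}
\|\nu*\chi_R(y)\|_n\le CR^{-(s/H-d)/2+\ep}.
\end{equation}
\end{proposition}

\begin{proof}
For $t\in[0,1)^n$ let $D_j=D_{V_j}(t_j)$, where $V_j$ is spanned by the $x_\theta(t_l)$ with $l<j$
and $\theta\in\R^d$. By Lemma \ref{cov1}, $\mu\{D_V\le u\}\le Cu^{(s-\ep)/H}$ for $0<u\le1$,
uniformly over $\dim V\le nd$. Integrating in the order $t_n,\dots,t_1$, we get
\begin{equation}\label{Dp}
\int\prod_{j=1}^nD_j^{-p}\,d\mu^n\le C_p,\qquad 0<p<s/H .
\end{equation}

Let $K_j$ be the set of $(\xi_1,\dots,\xi_j)$ with all $|\xi_l|\le R$ and
$\|\sum_{l\le j}x_{\xi_l}(t_l)\|\le1$. On $K_j$ we have $|\xi_j|\le\min\{R,1/D_j\}$. Two points of
$K_j$ with the same $\xi_j$ differ by an element of $2K_{j-1}\times\{0\}$. By induction, the volume
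of $K_n$ is at most $C\prod_j\min\{R,1/D_j\}^d$. If the bound $1$ in the definition of $K_n$ is replaced
by $a\ge1$, the resulting set lies in $aK_n$. Summing over integers $a$ gives
\begin{equation}\label{Phi}
\Phi_R(t):=\int_{|\xi_1|,\dots,|\xi_n|\le R}
\exp\Big(-\Big\|\sum_jx_{\xi_j}(t_j)\Big\|^\alpha\Big)d\xi\le C\prod_{j=1}^n\min\{R,1/D_j\}^d .
\end{equation}
By Fourier inversion, $\E[(\nu*\chi_R(y))^n]\le C\int\Phi_R\,d\mu^n$. For $p\le d$ we have
$\min\{R,1/D\}^d\le R^{d-p}D^{-p}$. So \eqref{ma} follows from \eqref{Dp}.

For \eqref{mb} we put $R=|\xi|$. In proving \eqref{mb} and \eqref{mc} we may assume that $R$ is large
and $\ep$ is small, and a fixed multiple of $\ep$ in the exponent is harmless. Take $m$ from
Lemma \ref{cov2}, and let $M=\lfloor R^{(1-\ep)/(Hm)}\rfloor$ and $\rho=M^{-m}$. Then
$R^{\ep-1}\le\rho^H\le CR^{\ep-1}$, and so
\begin{equation}\label{off}
\Big\|\sum_jx_{\xi_j}(t_j)\Big\|\ge R^\ep\qquad\text{if }t\notin S_\rho\text{ and }
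R/4\le|\xi_j|\le R\text{ for all }j .
\end{equation}

Let $I_i(t)$ be the interval of level $i$ containing $t$, and consider the ratios
$\mu(I_{i+1}(t))/\mu(I_i(t))$, $0\le i<m$. The points at which some ratio is at most $\rho^B$ have
total mass at most $m\rho^{B-1}|\mu|$. For a large constant $B$, their contribution to \eqref{mb} and
\eqref{mc} is negligible. Partition the other points according to the integers $k_i\ge0$ for which the
$i$th ratio lies in $(2^{-k_i-1},2^{-k_i}]$. There are at most $(C\log R)^m$ classes. By Minkowski's
inequality it suffices to estimate the image $\nu_E$ of the restriction of $\mu$ to one class $E$.

The set $E$ satisfies the hypothesis of Lemma \ref{cov2} with $b_i=2^{k_i+1}$. An interval of level $m$
meeting $E$ has mass at most $\rho^s$, and also at most $2^m|\mu|/(b_0\cdots b_{m-1})$. Using the
geometric mean of these two bounds, we obtain from Lemma \ref{cov2} that
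\begin{equation}\label{mass}
\mu^n(S_\rho\cap E^n)\le C\rho^{-\ep}\big(|\mu|\rho^s\big)^{n/2}.
\end{equation}
Expanding $|\widehat{\nu_E}(\xi)|^n$ and using \eqref{off} with $\xi_j=\pm\xi$ gives
$$\E|\widehat{\nu_E}(\xi)|^n\le\mu^n(S_\rho\cap E^n)+|\mu|^ne^{-R^\ep},$$
which proves \eqref{mb}. For \eqref{mc}, take $d<p<s/H$. By \eqref{off}, \eqref{Phi},
H\"older's inequality and \eqref{Dp},
\begin{align*}
\E[(\nu_E*\chi_R(y))^n]&\le C\int_{S_\rho\cap E^n}\Phi_R\,d\mu^n+CR^{dn}e^{-R^\ep}\\
&\le C\mu^n(S_\rho\cap E^n)^{1-d/p}+CR^{dn}e^{-R^\ep}.
\end{align*}
Now insert \eqref{mass} and take $p$ close to $s/H$.
\end{proof}

The local time $L(\cdot,I)$ is the density of the occupation measure $\nu_I$, which is the image under $X$
of Lebesgue measure on the interval $I$. The Fourier dimension of a compact set in $\R^d$ is the supremum
of the $a\in[0,d]$ for which it carries a probability measure whose Fourier transform is $O(|\xi|^{-a/2})$.
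It never exceeds the Hausdorff dimension, and the set is a Salem set when the two are equal; see \cite{Kah}.

\begin{theorem}\label{main}
Suppose that $X$ satisfies {\rm(A1)}.
\begin{itemize}
\item[(i)] If $Hd\ge1$ and {\rm(A2)} holds, then \eqref{UD} holds almost surely.

\item[(ii)] If $Hd<1$, then almost surely $X$ has a local time $L(y,[a,b])$ that is continuous in $(y,a,b)$.
For each $\beta<1-Hd$ we have $L(y,I)\le C|I|^\beta$, locally uniformly. For each
$\gamma<\frac12(\frac1H-d)$, the function $L(\cdot,I)$ is locally of class $C^\gamma$.
If {\rm(A2)} also holds, then almost surely
\begin{equation}\label{inv}
\dimh\big(X^{-1}(F)\cap I\big)=1-Hd+H\dimh F
\end{equation}
for all compact intervals $I$ and all nonempty Borel sets $F\subseteq\{y:L(y,I)>0\}$.

\item[(iii)] Let $0<s\le1$, and let $\mu$ be a compactly supported measure with $\mu(I)\le C|I|^s$ for all
intervals $I$. Almost surely its image $\nu$ satisfies $\widehat\nu(\xi)=O(|\xi|^{-\gamma})$ for every
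$\gamma<s/(2H)$, and $\nu$ has a continuous density if $s>Hd$. If {\rm(A2)} holds and $E\subset\R$ is compact,
then almost surely $X(E)$ is a Salem set of dimension $\min\{d,\frac1H\dimh E\}$, and it has interior points
if $\dimh E>Hd$.
\end{itemize}
In particular, for a Gaussian process all these conclusions follow from {\rm(A1)} alone.
\end{theorem}

\begin{proof}
By stationarity of the increments and countable stability of the dimensions, it is enough to work on the
unit interval under \eqref{incr}. We use the following consequence of Markov's inequality and the
Borel--Cantelli lemma.
\begin{itemize}
\item[$(*)$] Suppose that for each $R=2,4,8,\dots$ we are given at most $CR^B$ random variables, whose
$L^n$ norms are bounded by a constant $C_n$ for every even $n$. Then almost surely their maximum modulus
is $O(R^\ep)$ for every $\ep>0$.
\end{itemize}

\smallskip
\emph{Part 1 (Uniform dimension of images).}
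The upper bounds in \eqref{UD} follow from (A2). For the lower bounds, take $\chi\ge0$ in
Proposition \ref{mom} with $\chi\ge1$ on the unit ball. Then
$\nu_{[0,1]}(B(y,1/R))\le R^{-d}\nu_{[0,1]}*\chi_R(y)$. Apply \eqref{ma} with $s=1$, and then $(*)$ to the
points $y$ of a $(2R)^{-1}$-net of $B(0,R)$. Since $X([0,1])$ is bounded, almost surely
$$\sup_y\nu_{[0,1]}(B(y,r))\le C_\ep r^{1/H-\ep}\qquad\text{for all }r\in(0,1]\text{ and }\ep>0 .$$
Let $\gamma<H$, and cut $[0,1]$ into intervals of length between $\frac12r^{1/\gamma}$ and $r^{1/\gamma}$.
By (A2), each one that meets $X^{-1}(B(y,r))$ is mapped into $B(y,Cr)$. Hence
\begin{equation}\label{count}
X^{-1}(B(y,r))\text{ meets at most }2r^{-1/\gamma}\nu_{[0,1]}(B(y,Cr))\text{ of these intervals.}
\end{equation}
Take $\gamma$ close to $H$. It follows that, for every $\ep>0$, the inverse image in $[0,1]$ of any ball
of radius $r\le1$ can be covered by $C_\ep r^{-\ep}$ intervals of length $r^{1/H}$.

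Thus a cover of $F\subseteq\R^d$ by balls with $\sum r_i^a\le1$ gives a cover of $X^{-1}(F)\cap[0,1]$ by
intervals with $\sum|I|^{H(a+\ep)}\le C_\ep$. Therefore $\dimh(X^{-1}(F)\cap[0,1])\le H\dimh F$ for all $F$.
Covers by equal balls give the same inequality for upper box dimension, and countable decompositions of $F$
then give it for packing dimension. Taking $F=X(E)$ proves (i).

\smallskip
\emph{Part 2 (Local times and inverse images).}
Let $\omega$ be a real even Schwartz function with $\widehat\omega=1$ on $\{|\xi|\le\frac12\}$ and
$\widehat\omega=0$ outside the unit ball. Put $\chi=\omega-\omega_{1/2}$. Then $\widehat\chi$ is supported in
$\{\frac14\le|\xi|\le1\}$, and every finite measure satisfies, in the sense of distributions,
\begin{equation}\label{LP}
\nu=\nu*\omega+\sum_{R=2,4,8,\dots}\nu*\chi_R .
\end{equation}
Let $Hd<s\le1$ and $0<\gamma<\frac12(\frac sH-d)$. We claim that almost surely
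\begin{equation}\label{LI}
|\nu_I*\chi_R(y)|\le C|I|^{1-s}R^{-\gamma}
\end{equation}
for all dyadic $R$, all $|y|\le R$ and all intervals $I\subseteq[0,1]$.

If $|I|^s\le R^{-d-\gamma}$, this follows from the trivial bound $C|I|R^d$. For the other intervals, apply
\eqref{mc} to $|I|^{s-1}$ times Lebesgue measure on $I$. By $(*)$ we get \eqref{LI} when $y$ and the endpoints
of $I$ lie on grids of mesh $R^{-B}$. The function $\nu_I*\chi_R(y)$ is Lipschitz in $y$ and in the endpoints,
with constant $CR^{d+1}$. So a large $B$ proves the claim.

Consequently the series \eqref{LP} for $\nu_I$ converges locally uniformly in $(y,I)$. Its sum is a jointly
continuous density $L(y,I)$, which is locally $O(|I|^{1-s})$. Taking $s$ close to $Hd$ gives the bound in $|I|$.
The estimate \eqref{LI} also holds with $\chi$ replaced by any of its partial derivatives. With $s=1$, it shows
that the derivatives of order $k$ of $\nu_I*\chi_R$ are locally $O(R^{k-\gamma})$. This gives the stated
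regularity in $y$.

Assume now (A2). Then $L(\cdot,I)$ vanishes outside the compact set $X(I)$, so these bounds hold for all $y$,
and the measure $L(y,\cdot)$ is carried by $X^{-1}(y)$. Let $\gamma<H$. By \eqref{count}, the inverse image of
a ball of radius $r$ can be covered by $Cr^{d-1/\gamma}$ intervals of length $r^{1/\gamma}$. Letting
$\gamma\uparrow H$ gives the upper bound in \eqref{inv}.

For the lower bound let $0<a<\dimh F$, or $a=0$ if $\dimh F=0$. By Frostman's lemma there is a probability
measure $\pi$ on a compact subset of $F$ with $\pi(B(y,r))\le Cr^a$. The measure
$\lambda=\int L(y,\cdot\cap I)\,\pi(dy)$ is nonzero and is carried by $X^{-1}(F)\cap I$. For compact intervals
$I'\subseteq I$ and $\beta<1-Hd$,
$$\lambda(I')\le\sup_yL(y,I')\cdot\pi(X(I'))\le C|I'|^{\beta+\gamma a}.$$
The mass distribution principle completes the proof of (ii).

\smallskip
\emph{Part 3 (Salem sets and interior points).}
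We may normalize $\mu$ so that Proposition \ref{mom} applies. Since $\E\int|X(t)|^{1/2}\mu(dt)<\infty$, the
function $\widehat\nu$ is almost surely H\"older continuous of order $\frac12$ on $\R^d$. Apply \eqref{mb} and
$(*)$ to an $R^{-B}$-net of $\{R\le|\xi|\le2R\}$, with $B$ large. This gives the decay of $\widehat\nu$.
If $s>Hd$, then \eqref{mc} and $(*)$ show, as in Part 2, that \eqref{LP} converges locally uniformly.
So $\nu$ has a continuous density.

A compact set $E$ carries such a nonzero measure $\mu$ for every $0<s<\dimh E$, and under (A2) the image $\nu$
is carried by the compact set $X(E)$. Hence the Fourier dimension of $X(E)$ is at least
$\min\{d,\frac1H\dimh E\}$. By (A2), its Hausdorff dimension is at most this number. If $s>Hd$, then $X(E)$
contains the nonempty open set on which the density of $\nu$ is positive.
\end{proof}

For Gaussian processes with i.i.d.\ coordinates, the hypotheses of part (i) are necessary.

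\begin{theorem}\label{converse}
Let $X$ be a continuous centered Gaussian process in $\R^d$ with stationary increments and i.i.d.\ coordinates.
Let $\sigma(h)^2=\E(X_1(h)-X_1(0))^2$ and $0<H<1$. Then \eqref{UD} holds almost surely if and only if
$$Hd\ge1\qquad\text{and}\qquad\lim_{h\downarrow0}\frac{\log\sigma(h)}{\log h}=H .$$
\end{theorem}

\begin{proof}
Sufficiency is Theorem \ref{main}(i). Assume \eqref{UD}. Taking $E=[0,1]$ gives $Hd\ge1$.

Suppose that $\sigma(h_n)\ge h_n^{H-\ep}$ for some $\ep\in(0,H)$ and some sequence $h_n\downarrow0$. Fix
$0<a<\ep/4$ and let $K_n=\lceil h_n^{-a}\rceil$. After passing to a subsequence, $h_{n+1}\le h_n/2$ and
$\log(K_1\cdots K_{n-1})=o(\log K_n)$. Since $\sigma$ is continuous, there is a set $T_n\subseteq[0,h_n]$ of
$K_n$ points, including $0$, at which $\sigma$ takes the values $j\sigma(h_n)/K_n$, $0\le j<K_n$. By the triangle
inequality, $\sigma(u-u')\ge\sigma(h_n)/K_n$ for distinct $u,u'\in T_n$.

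Let $E=T_1+T_2+\cdots$. For $2h_{n+1}\le r<2h_n$, this compact set is covered by $K_1\cdots K_n\le r^{-a-o(1)}$
intervals of length $r$. So $\dimp E\le a$. Fix $t\in T_1+\dots+T_k$. For $n>k$ we have $t+T_n\subseteq E$, and
with probability at least $1-1/K_n$ the $K_n$ points $X(t+u)$, $u\in T_n$, are $h_n^{H-\ep}K_n^{-4}$-separated.
Such $t$ form a countable dense subset of $E$. By the Borel--Cantelli lemma and continuity, almost surely every
nonempty relatively open subset of $X(E)$ has upper box dimension at least $a/(H-\ep+4a)$. By Baire's theorem,
$\dimp X(E)\ge a/(H-\ep+4a)>a/H$, contrary to \eqref{UD}. Therefore $\sigma(h)\le h^{H-o(1)}$, and (A2) holds.

Next suppose that $\sigma(h_n)\le h_n^{H+\ep}$, where $\ep\in(0,1)$ and $h_n\le2^{-n}$. Almost surely, for large $n$,
all increments $X((j+1)h_n)-X(jh_n)$ with $0\le jh_n\le1$ have modulus at most $h_n^{H+\ep}\log(1/h_n)$.
Together with (A2), this shows that the image of each subinterval of $[0,1]$ of length $h_n^{1-\ep}$ has diameter
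at most $h_n^{H-o(1)}$. Hence $\dimh X([0,1])\le(1-\ep)/H$, again contrary to \eqref{UD}.
\end{proof}

\begin{remark}\label{drift}
The proof of Proposition \ref{mom} uses only the modulus of the characteristic functions. Hence the assertions
on local times in Theorem \ref{main}(ii), and those on $\nu$ in (iii), remain true for $X+f$, where $f$ is any
locally bounded Borel function. By conditioning, $f$ may also be a continuous process independent of $X$.
\end{remark}

\begin{remark}
The restriction $H<1$ cannot be dropped. If $X(t)=tX(1)$ and $d\ge2$, then $X([0,1])$ is a segment, which has
Fourier dimension $0$. Also, our constants grow rapidly with $n$, so the method does not give the exact
logarithmic factors that strong local nondeterminism provides.
\end{remark}

\section{Examples}

\subsection{Gaussian processes with arbitrary spectrum}\label{sec:gauss}
Let $X$ be a Gaussian process with stationary increments and i.i.d.\ coordinates, with
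$\sigma(h)^2=\int_0^\infty(1-\cos\lambda h)\,\Delta(d\lambda)$. Only the tail of the spectral measure $\Delta$
matters for our results.

\begin{theorem}\label{spec}
If $\Delta((\Lambda,\infty))=\Lambda^{-2H+o(1)}$ as $\Lambda\to\infty$, where $0<H<1$, then $X$ satisfies
{\rm(A1)} and {\rm(A2)}, and Theorem \ref{main} applies.
\end{theorem}

\begin{proof}
Integration by parts gives $\sigma(h)^2\le2\int\min\{1,\lambda^2h^2\}\Delta(d\lambda)\le h^{2H-o(1)}$.
Fix $\ep\in(0,1)$. For small $h$, the interval $(h^{\ep-1},h^{-1}]$ has $\Delta$-measure at least $h^{2H}$, and
$1-\cos\lambda h\ge h^{2\ep}/4$ on it. So $\sigma(h)^2\ge h^{2H+2\ep}/4$.
\end{proof}

For example, let $b>1$, let $\xi_k,\xi_k'$ be independent standard Gaussian vectors in $\R^d$, and consider the
random Weierstrass function
$$W(t)=\sum_{k\ge0}b^{-kH}\big(\xi_k\cos b^kt+\xi_k'\sin b^kt\big).$$
For $d=2$ and $H=\frac12$ it doubles the dimension of every set, as planar Brownian motion does. For $Hd<1$ it has
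a jointly continuous local time and its range contains a ball. For all $H$ and $d$, it maps each fixed compact set
almost surely to a Salem set.

When $b$ is an integer, $W$ is not locally nondeterministic. Indeed, let $h=2\pi b^{-k}$ and $0<u<h$. All terms of
index at least $k$ cancel in
$$\big(W(t+h+u)-W(t+h)\big)-\big(W(t+u)-W(t)\big).$$
So the coordinates of this vector have variance at most $Cu^2h^{2H-2}$, which is $o(u^{2H})$ as $u/h\to0$.
The later increment is thus predicted almost exactly by the earlier one.

For interior points, a lower bound on the spectrum suffices. Consider a Gaussian Fourier series
$$Y(t)=\sum_{k\ge1}a_k(\xi_k\cos kt+\xi_k'\sin kt),\qquad s_j^2=\sum_{2^j\le k<2^{j+1}}a_k^2 .$$
Kahane \cite[Chapter 14]{Kah} studied the dimension and Lebesgue measure of $Y(E)$ in terms of the $s_j$.

\begin{theorem}
Suppose that $Y$ is almost surely continuous and that $s_j\ge2^{-jH}$ for all large $j$, where $0<H<1$.
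If $E$ is compact and $\dimh E>Hd$, then $Y(E)$ almost surely has interior points.
\end{theorem}

\begin{proof}
For large $j$, multiply the coefficients in the $j$th block by $2^{-jH}/s_j\le1$. The resulting series $X$
satisfies the hypothesis of Theorem \ref{spec}. The process $Y$ has the law of $X+f$, where $f$ is an independent
Gaussian Fourier series, which has a continuous version because $X$ and $Y$ do. By Remark \ref{drift}, the compact
set $Y(E)$ carries a nonzero measure with a continuous density.
\end{proof}

\subsection{Self-similar stable processes}
Joint continuity of local times of stable processes was proved by Nolan \cite{Nolan} under local nondeterminism,
and by K\^ono and Shieh \cite{KS} under approximate independence of increments. For $\alpha\ge1$ and $0<H<1$,
self-similar processes with stationary increments need neither assumption.

\begin{theorem}
Let $1\le\alpha\le2$ and $0<H<1$. Let $X$ be a measurable, $H$-self-similar, symmetric $\alpha$-stable process in
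$\R^d$ with stationary increments, such that $X(1)$ is not concentrated on a proper subspace. If $Hd<1$, then $X$
has a jointly continuous local time, with the regularity stated in Theorem \ref{main}(ii).
\end{theorem}

\begin{proof}
We have $\|x_\theta(h)\|=|h|^H\|x_\theta(1)\|$, and $\theta\mapsto\|x_\theta(1)\|$ is a norm on $\R^d$.
So (A1) holds.
\end{proof}

\subsection{Random fields}
Finally, we remove local nondeterminism from the multiparameter theorems of Pitt \cite{Pitt} and of Monrad and
Pitt \cite{MP}, for fields with stationary increments.

\begin{theorem}
Let $\{X(t),t\in\R^N\}$ be a continuous centered Gaussian field in $\R^d$ with stationary increments that satisfies
{\rm(A1)}. If $N\le Hd$, then \eqref{UD} holds almost surely. If $N>Hd$, then almost surely $X$ has a jointly
continuous local time, and
$$\dimh\big(X^{-1}(F)\cap I\big)=N-Hd+H\dimh F$$
for all compact boxes $I$ and all nonempty Borel sets $F\subseteq\{y:L(y,I)>0\}$.
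\end{theorem}

\begin{proof}
Rescale so that \eqref{incr} holds for increments of length at most $\sqrt N$. Lemmas \ref{sep} and \ref{cov1}
hold on $[0,1]^N$, with cubes in place of intervals. In Lemma \ref{sep}, take $\varphi$ supported in the unit ball
of $\R^N$, replace $\eta$ by $\eta/N$ in the definition of $G$, and cut a cube of side $\diam Z_i$ containing $Z_i$
into $(2NG^2)^N$ equal cubes. In Lemma \ref{cov1}, replace $\ep$ by $\ep/N$ in the choice of $Z$ and $\eta$.
Hence \eqref{Dp}, \eqref{Phi} and \eqref{ma} hold for measures with $\mu(I)\le(\diam I)^s$, $0<s\le N$.
Part 1 of the proof of Theorem \ref{main}, with $s=N$, now gives \eqref{UD} when $N\le Hd$.

Let $N>Hd$, and define $S_\rho\subseteq([0,1)^N)^n$ as before. Fix $v_1,\dots,v_n\in[0,1)^{N-1}$. The proof of
Lemma \ref{cov2} applies to the curves $x_j(t)=x_{\theta_j}(t,v_j)$, with shifts and smoothing in the first variable
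only, and its constants do not depend on the $v_j$. Take $E=[0,1)$ and $b_i=M$, and integrate over the $v_j$.
This shows that $S_\rho$ has Lebesgue measure at most $\rho^{n/2-\ep}$.

Let $d<p<s/H$ with $s\le N$, and let $I\subseteq[0,1]^N$ be a box. Applying \eqref{Dp} to $(\diam I)^{s-N}$ times
Lebesgue measure on $I$ gives
$$\int_{I^n}\prod_jD_j^{-p}\,dt\le C(\diam I)^{n(N-s)}.$$
The H\"older argument used for \eqref{mc} then yields
$$\|\nu_I*\chi_R(y)\|_n\le C(\diam I)^{(N-s)d/p}\,R^{-(1-d/p)/(2H)+\ep}.$$
The exponent of $R$ is negative for small $\ep$, and that of $\diam I$ tends to $N-Hd$ as $s\downarrow Hd$.
As in Part 2, we obtain a jointly continuous local time with $\sup_yL(y,I)\le C(\diam I)^\beta$ for every
$\beta<N-Hd$. The covering and mass distribution arguments of Part 2, with cubes in place of intervals, give the
dimension formula.
\end{proof}

\end{document}
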